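\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[top=2cm, bottom=2cm, left=2.5cm, right=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\Id{\operatorname{Id}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\ii{\sqrt{-1}}
\newcommand\dd{\mathrm{d}}

\begin{document}
\title{On quarter-pinched spheres without elliptic closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Riemannian metrics on the sphere $S^n$ whose sectional curvature satisfies $\delta<K\leq 1$. By results of Ballmann, Thorbergsson and Ziller, such a metric has an elliptic closed geodesic if $\delta=9/16$, and $\delta=1/4$ is enough when $n=2$. We prove that quarter pinching is not enough in any higher dimension. For every $n\geq 3$ and every $\delta<1/3$, we construct such a metric of class $C^2$ with no elliptic closed geodesic, and smooth ones with no elliptic closed geodesic below a prescribed length. The examples come from a general criterion, based on the monotone motion of Krein definite multipliers, for removing all elliptic closed geodesics under given curvature bounds.
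\end{abstract}

\section{Introduction}
\subsection{The problem and the main results}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n=m+1$, and let $\gamma$ be a closed geodesic of unit speed and length $L$. In a parallel orthonormal frame, the normal Jacobi fields along $\gamma$ are the solutions of
\begin{equation}\label{eq: jacobi}
 y''(t)+R(t)y(t)=0,\qquad R(t+L)=QR(t)Q^{-1}.
\end{equation}
Here $R(t)$ is a real symmetric $m\times m$ matrix. The matrix $Q\in \mathrm{O}(m)$ accounts for the holonomy: a normal field closes up after time $L$ exactly when $y(t+L)=Qy(t)$. The linearized Poincar\'e map of $\gamma$ is the symplectic matrix
\begin{equation}\label{eq: P}
 P:(y(0),y'(0))\mapsto(Q^{-1}y(L),Q^{-1}y'(L)).
\end{equation}
The geodesic is called \emph{elliptic} if all eigenvalues of $P$ lie on the unit circle $U$, and \emph{hyperbolic} if none does. Jordan blocks and the eigenvalues $\pm1$ are allowed in the first case, which is called elliptic-parabolic in \cite{BTZ}. These notions make sense for metrics of class $C^2$, since their curvature is continuous and their geodesic flow is $C^1$.

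The search for elliptic closed geodesics in positive curvature goes back to Poincar\'e \cite{Poincare}, who claimed that every convex surface has a simple one. Grjuntal showed that this is false, but Contreras and Oliveira proved that a $C^2$-dense set of metrics on $S^2$ have an elliptic closed geodesic; see \cite{CO} for both results. In arbitrary dimension, the basic result is the following theorem from \cite{BTZ}, which builds on work of Thorbergsson \cite{Thorbergsson}.

\begin{theorem}[Ballmann--Thorbergsson--Ziller]\label{thm: BTZ}
Consider a smooth metric on $S^n$ with $\delta\leq K\leq 1$. If $\delta>1/4$, it has a non-hyperbolic closed geodesic. If $\delta>9/16$, it has an elliptic closed geodesic. In both cases the geodesic has length at most $2\pi/\sqrt{\delta}$.
\end{theorem}

Because of the length bound, the theorem extends to $C^2$ metrics by approximation. It leaves open whether quarter pinching already forces an \emph{elliptic} closed geodesic, and several facts point in that direction. The answer is yes on $S^2$, where non-hyperbolic means elliptic, and on $\mathbb{R}P^n$ for every $n$; see \cite{BTZ}, and \cite{Rad07,AM} for versions for Finsler metrics and Reeb flows. Under the Finsler analogue of quarter pinching, a sphere with finitely many prime closed geodesics has an elliptic one \cite{WWang}, and even two \cite{Duan}. As far as we know, the constant $9/16$ has not been lowered for any $n\geq3$, and no quarter-pinched counterexample was known.

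We show that the answer is no for all $n\geq 3$.

\begin{theorem}\label{thm: main}
Let $n\geq 3$ and $0<\delta<1/3$. There is a Riemannian metric of class $C^2$ on $S^n$ with $\delta<K\leq 1$ which has no elliptic closed geodesic. Moreover, for every $T>0$, there is a smooth metric on $S^n$ with $\delta<K\leq1$ which has no elliptic closed geodesic of length at most $T$.
\end{theorem}

The closest earlier constructions concern Reeb flows. Colin, Ghiggini and Honda \cite{CGH} eliminated elliptic orbits up to a given period in dimension three. Shibata \cite{Shibata} recently constructed a strictly convex $C^2$ hypersurface in $\mathbb{R}^4$ whose closed characteristics are all hyperbolic. He removes the elliptic orbits with periods between $\ell$ and $2\ell$ by a perturbation of size $O(1/\ell)$, cuts it off logarithmically so that the new orbits are at least twice as long, and sums over dyadic $\ell$. Y.~Wang \cite{YWang} extended this to all dimensions, and also obtained non-reversible $C^2$ Finsler metrics on $S^n$ with only hyperbolic closed geodesics. We use their dyadic scheme.

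Their arguments do not give Theorem~\ref{thm: main}, for two reasons. First, they perturb the Hamiltonian freely near an orbit in phase space. We can only change $R$ in \eqref{eq: jacobi}, and every geodesic which crosses the support of the perturbation is affected. Second, the first steps of the scheme are large perturbations, and Theorem~\ref{thm: BTZ} shows that curvature bounds can obstruct them. So we need a condition which allows a step to be made within given curvature bounds, and which is inherited by the closed geodesics created in that step.

To state the condition, we call a triple $(L,Q,R)$ as in \eqref{eq: jacobi}, with $R$ smooth, a \emph{Jacobi system}. It is elliptic if the matrix \eqref{eq: P} has all its eigenvalues on $U$. We write $R<\tilde R$ if $\tilde R(t)-R(t)$ is positive definite for all $t$, and we identify numbers with scalar matrices.

\begin{defn}\label{defn: bracketed}
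Let $0<a<b$. A Jacobi system $(L,Q,R)$ is \emph{bracketed} in $(a,b)$ if there are non-elliptic Jacobi systems $(L,Q,R^{-})$ and $(L,Q,R^{+})$ with
\[a<R^{-}<R<R^{+}<b.\]
We call $R^-$ a \emph{lower barrier} and $R^+$ an \emph{upper barrier}. A closed geodesic is bracketed if its Jacobi system is.
\end{defn}

\begin{theorem}\label{thm: criterion}
Let $M$ be a closed manifold of dimension $n\geq3$, and let $0<a<b$. Suppose that $M$ has a smooth metric with $a<K<b$ whose closed geodesics are all bracketed in $(a,b)$.
\begin{itemize}
\item[a)] For every $T>0$, there is a smooth metric on $M$ with $a<K<b$ and with no elliptic closed geodesic of length at most $T$.
\item[b)] For every $\eta>0$, there is a $C^2$ metric on $M$ with $a-\eta\leq K\leq b+\eta$ and with no elliptic closed geodesic.
\end{itemize}
\end{theorem}

\begin{remark}
Let $\delta_n$ be the infimum of the numbers $\delta>0$ such that every $C^2$ metric on $S^n$ with $\delta\leq K\leq1$ has an elliptic closed geodesic. Theorems~\ref{thm: BTZ} and \ref{thm: main} give
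\[\delta_2\leq\tfrac14,\qquad \tfrac13\leq\delta_n\leq\tfrac{9}{16}\quad\text{for }n\geq3.\]
We do not determine $\delta_n$. We also do not know whether the first metric in Theorem~\ref{thm: main} can be taken smoother than $C^2$. The second part of the theorem shows that, even for smooth metrics, no pinching constant below $1/3$ yields an elliptic closed geodesic with a length bound.
\end{remark}

The proof of Theorem~\ref{thm: criterion} rests on the following observation. Suppose that the eigenvalues of $P$ are Krein definite, and look at the one closest to $1$. Depending on its Krein sign, it moves away from $1$ when $R$ is pushed towards the upper barrier or towards the lower one. Stability is therefore lost before the barrier is reached, and before the geodesic degenerates. The geodesics created by this deformation inherit the barriers.

For Theorem~\ref{thm: main}, we apply the criterion to Berger spheres and their even-dimensional analogues. The round sphere would only give $\delta<1/9$. The gain comes from the holonomy along the Hopf circles, which has no counterpart on $S^2$.

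\subsection{Organization of the paper}
Section~\ref{sect: prelim} contains the notation and the perturbation lemmas for Jacobi systems and for metrics. Parts a) and b) of Theorem~\ref{thm: criterion} are proved in Sections~\ref{sect: a} and \ref{sect: b}, and Theorem~\ref{thm: main} is deduced in Section~\ref{sect: main}. Two local computations are given in the appendix.

\section{Preliminaries}\label{sect: prelim}
\subsection{Notations and definitions}
\begin{itemize}
\item Closed geodesics have unit speed and need not be prime. We identify two of them if they differ by a shift or a reversal of time. The $q$-th iterate of $\gamma$ is denoted by $\gamma^q$.
\item A Jacobi system is \emph{degenerate} if $1$ is an eigenvalue of $P$. Its $q$-th iterate is $(qL,Q^q,R)$, with Poincar\'e map $P^q$. So a system is elliptic iff its iterates are, and the iterates of a bracketed system are bracketed.
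\item A perturbation $B$ of $R$ is always smooth and symmetric, with $B(t+L)=QB(t)Q^{-1}$. We denote by $\|B\|$ the maximum of its operator norm.
\item We say that $(L_k,Q_k,R_k)$ \emph{converges} to $(L,Q,R)$ if $L_k\to L$, $Q_k\to Q$, $\sup_k\|R_k\|<\infty$, and $R_k\to R$ uniformly on compact subsets of $(0,L)\setminus Z$ for some finite set $Z$. For bounded coefficients, the fundamental solution of \eqref{eq: jacobi} is Lipschitz in $R$ for the $L^1$ norm. Hence the Poincar\'e maps then converge.
\item The Hermitian product $\langle\cdot,\cdot\rangle$ on $\mathbb{C}^m$ is linear in the first variable. We identify a solution $y$ of \eqref{eq: jacobi} with $(y(0),y'(0))$. The symplectic form on real solutions and the \emph{Krein form} on complex solutions are
\[\Omega(y,z)=\langle y,z'\rangle-\langle y',z\rangle,\qquad \kappa(y)=\operatorname{Im}\langle y',y\rangle.\]
Both are independent of $t$ and invariant under $P$.
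\item A Jacobi system is \emph{strongly stable} if it is elliptic and $\kappa(y)\neq0$ for every eigenvector $y$ of $P$. Then $\kappa$ is definite on each eigenspace, and its sign there is the \emph{Krein sign} of the eigenvalue.
\item Curvature tensors are normalized so that $\Rm(v,w,v,w)$ is the sectional curvature for orthonormal $v,w$. The \emph{Jacobi operator} of a field $\Delta$ of algebraic curvature tensors along $\gamma$ is $\Delta(\gamma',\cdot,\gamma',\cdot)$, restricted to the normal bundle $N$.
\item For a number $r$, let $\mathcal{E}(B,r)$ be the tensor along $\gamma$ whose curvature operator on $(\gamma'\wedge N)\oplus\Lambda^2N$ is $B\oplus r\Id$. This operator is diagonal in a basis of the form $\{e_i\wedge e_j\}$, so the Bianchi identity holds. The Jacobi operator of $\mathcal{E}(B,r)$ is $B$, and its sectional curvatures are convex combinations of $r$ and the eigenvalues of $B$.
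\end{itemize}

\subsection{Properties of Jacobi systems}
We recall some elementary facts from Krein's theory, see \cite[Chapter~III]{YS}. The form $\kappa$ vanishes on real vectors, and on the eigenvector of any non-trivial Jordan block with eigenvalue on $U$. So for a strongly stable system, $P$ is diagonalizable and $\pm1$ are not eigenvalues. Strong stability is an open condition, since $\kappa$ stays definite on the perturbed spectral subspaces. Non-ellipticity is also an open condition.

The first lemma is a version, for perturbations of $R$ alone, of the theorem of Gelfand and Lidskii \cite{GL} that Krein's condition is necessary for robust stability.

\begin{lemma}\label{lem: neutral}
If $(L,Q,R)$ is not strongly stable, then there are perturbations $B$, with $\|B\|$ arbitrarily small, such that $(L,Q,R+B)$ is not elliptic.
\end{lemma}
\begin{proof}
We may assume that the system is elliptic. Then $Py=\omega y$ for some $\omega\in U$ and some solution $y\neq0$ with $\kappa(y)=0$. We first find an open interval $I\subset(0,L)$ and smooth real symmetric matrices $S(t)$ such that $y'=Sy$ on $I$.

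Suppose that the real $m\times2$ matrix $Y=(\operatorname{Re}y,\operatorname{Im}y)$ has rank two at some point of $(0,L)$, and hence on an interval $I$. The condition $\kappa(y)=0$ says that $Y^TY'$ is symmetric. With $W=(Y^TY)^{-1}Y^T$, the matrix
\[S=Y'W+(Y'W)^T-W^TY^TY'W\]
is symmetric and satisfies $SY=Y'$. Otherwise, on some interval $I$ we can write $y=e^{\ii\alpha}v$, with $\alpha$ and $v\neq0$ real and smooth. Then $0=\kappa(y)=\alpha'|v|^2$, so $\alpha$ is constant, and we use the same formula with $Y=v$.

Now take a smooth real function $f$ on $[0,L]$ with $f(0)=0$, $f(L)=1$ and $f'$ compactly supported in $I$. On $[0,L]$, put
\[B=-(\varepsilon f''+\varepsilon^2f'^2)\Id-2\varepsilon f'S.\]
Then $z=e^{\varepsilon f}y$ solves $z''+(R+B)z=0$ on $[0,L]$. Hence $e^{\varepsilon}\omega\notin U$ is an eigenvalue for the new system, and $\|B\|=O(\varepsilon)$.
\end{proof}

The next lemma is Krein's monotonicity, together with a bound on the speed.

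\begin{lemma}\label{lem: motion}
Suppose that $(L,Q,R+uD)$ is strongly stable for all $u$ in an interval. Let $\theta(u)$ be the smallest number in $(0,\pi)$ such that $e^{\ii\theta(u)}$ is an eigenvalue of its Poincar\'e map $P_u$. Then the Krein sign $\sigma$ of this eigenvalue does not depend on $u$, and $\theta$ is increasing if $\sigma D>0$. If $D=\sigma\Id$ and $R+uD\leq\beta$ on the interval, where $\beta>0$, then $\theta(u)-uL/(2\sqrt\beta)$ is non-decreasing.
\end{lemma}
\begin{proof}
Fix $u_0$. The spectral subspace of $P_u$ for the eigenvalues near $e^{\ii\theta(u_0)}$ is analytic in $u$ near $u_0$. On it, $\kappa$ is definite and $P_u$ is unitary for $\kappa$. In particular, $\sigma$ is locally constant. By Rellich's theorem \cite[Chapter~II, \S6]{Kato}, these eigenvalues form analytic branches $e^{\ii\vartheta(u)}$ with analytic eigenvectors $y=y_u$. Near $u_0$, the function $\theta$ is the minimum of these branches $\vartheta$.

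For one branch, $z=\partial_uy$ satisfies
\[z''+(R+uD)z=-Dy,\qquad z(t+L)=e^{\ii\vartheta}Q\left(z(t)+\ii\,\frac{\dd\vartheta}{\dd u}\,y(t)\right).\]
The $t$-derivative of $\langle z,y'\rangle-\langle z',y\rangle$ is $\langle Dy,y\rangle$. Integrating over $[0,L]$, we get
\begin{equation}\label{eq: speed}
 2\kappa(y)\frac{\dd\vartheta}{\dd u}=\int_0^L\langle Dy,y\rangle\,\dd t.
\end{equation}
So $\vartheta$ is increasing if $\sigma D>0$. If $R+uD\leq\beta$, integration by parts gives $\int_0^L|y'|^2\leq\beta\int_0^L|y|^2$, and therefore
\[L|\kappa(y)|\leq\int_0^L|y||y'|\,\dd t\leq\sqrt\beta\int_0^L|y|^2\,\dd t.\]
For $D=\sigma\Id$, formula \eqref{eq: speed} then gives $\dd\vartheta/\dd u\geq L/(2\sqrt\beta)$.
\end{proof}

We say that $B$ \emph{destabilizes} $(L,Q,R)$ if $(L,Q,R+sB)$ is non-degenerate for all $s\in[0,1]$ and non-elliptic for $s=1$. Part ii) of the next lemma plays the role of \cite[Lemma~3.1]{Shibata} and \cite[Lemma~2.1]{YWang}.

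\begin{lemma}\label{lem: destabilize}
Let $(L,Q,R)$ be non-degenerate.
\begin{itemize}
\item[i)] If it has barriers $R^{\pm}$, then it is destabilized by some $B$ with $R^-<R+B<R^+$.
\item[ii)] If $\beta>0$, $R\leq\beta-1$ and $L\geq2\pi\sqrt\beta$, then it is destabilized by some $B$ with $\|B\|<7\sqrt\beta/L$.
\end{itemize}
\end{lemma}
\begin{proof}
If the system is not strongly stable, both statements follow from Lemma~\ref{lem: neutral}. Otherwise, let $\sigma$ be the Krein sign of $e^{\ii\theta(0)}$. Put $D=R^{\sigma}-R$ in case i) and $D=\sigma\Id$ in case ii), so that $\sigma D>0$. Let $[0,u_*)$ be the maximal interval on which $R+uD$ is strongly stable.

In case i), we have $u_*<1$, because $R+uD$ is non-elliptic for $u$ near $1$. In case ii), we have $R+uD\leq\beta$ for $0\leq u\leq1$. Since $\theta<\pi$, Lemma~\ref{lem: motion} gives $u_*<2\pi\sqrt\beta/L\leq1$.

In both cases $\theta$ increases on $[0,u_*)$. By continuity, for $u\in[0,u_*]$ there is no eigenvalue $e^{\ii\vartheta}$ with $|\vartheta|<\theta(0)$. So the system is non-degenerate on this closed interval. It is not strongly stable at $u_*$, and Lemma~\ref{lem: neutral} gives an arbitrarily small $B_0$ for which $R+u_*D+B_0$ is non-elliptic. If $B_0$ is small enough, $B=u_*D+B_0$ has the required properties.
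\end{proof}

\begin{lemma}\label{lem: open}
Suppose that $(L_k,Q_k,R_k)$ converges to a system which is bracketed in $(a,b)$, and that $a<R_k<b$. Then $(L_k,Q_k,R_k)$ is bracketed in $(a,b)$ for large $k$.
\end{lemma}
\begin{proof}
Let $R^+$ be an upper barrier of the limit $(L,Q,R)$, and let $Z$ be the finite set in the definition of convergence. Take a smooth function $\psi$ with values in $[0,1]$ and with compact support in $(0,L)\setminus Z$. For large $k$, this support lies in $(0,L_k)$, and $R_k<R^+$ on it. Choose numbers $b_k$ with $R_k<b_k<b$, and put
\[R_k^+=\psi R^++(1-\psi)b_k\quad\text{on }[0,L_k].\]
This matrix equals the scalar $b_k$ near both endpoints, so it extends to a Jacobi system $(L_k,Q_k,R_k^+)$. We have $R_k<R_k^+<b$. The Poincar\'e map of this system differs from that of $(L,Q,R^+)$ by at most $C\int_0^L(1-\psi)\,\dd t+o(1)$, where $C$ depends only on $b$ and $L$. Choose $\psi$ so that the integral is small. Then $R_k^+$ is an upper barrier for large $k$. Lower barriers are obtained in the same way.
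\end{proof}

\subsection{Perturbations of metrics}
We define $C^1$ and $C^2$ norms of tensors by means of a smooth reference metric and its connection.

\begin{lemma}\label{lem: compact}
Let $g_k$ and $g$ be $C^2$ metrics on $M$ with $g_k\to g$ in $C^1$, and let $\gamma_k$ be closed geodesics of $g_k$ of length at most $T$. Then a subsequence converges in $C^1$, together with the lengths, to a closed geodesic of $g$. If $g_k\to g$ in $C^2$, then the matrices $Q$, $R$ and $P$ also converge in suitable frames, and the convergence of $R$ is uniform on bounded intervals.
\end{lemma}
\begin{proof}
In a finite atlas, the Christoffel symbols converge uniformly. So the accelerations of the $\gamma_k$ are uniformly bounded, and their lengths are bounded away from $0$. The first statement follows from the Arzel\`a--Ascoli theorem. The parallel frames converge as well. Under $C^2$ convergence, so do the curvature tensors.
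\end{proof}

By Lemmas~\ref{lem: open} and \ref{lem: compact}, each of the following properties is $C^2$-open among smooth metrics, for fixed $T$ and $\rho\geq1$:
\begin{itemize}
\item[(O1)] $a<K<b$, and all closed geodesics of length at most $T$ are bracketed in $(a,b)$;
\item[(O2)] for all closed geodesics of length at most $T$, the spectral radius of $P$ is greater than $\rho$.
\end{itemize}
Since $P$ is symplectic, (O2) with $\rho=1$ says that none of these geodesics is elliptic. By Lemma~\ref{lem: compact}, (O2) then also holds with some $\rho>1$.

We call a metric \emph{$T$-generic} if its closed geodesics of length at most $T$ are non-degenerate, and the prime ones among them are embedded and pairwise disjoint. There are then only finitely many of them. For a residual set of $C^2$ metrics, all closed geodesics are non-degenerate, by the bumpy metric theorem \cite{Abraham,Anosov}. If $n\geq3$, then for a residual set of $C^2$ metrics the prime closed geodesics are embedded and pairwise disjoint, by a theorem of Rademacher \cite{Rad24}. Being $T$-generic is a $C^2$-open condition, because a non-degenerate closed geodesic has a unique continuation. Hence, for $n\geq3$, \emph{every metric is a $C^2$ limit of smooth $T$-generic metrics}.

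The next lemma realizes a given change of curvature along closed geodesics. Deformations of this kind which preserve open curvature conditions are an instance of the local flexibility of B\"ar and Hanke \cite{BH}. The control of the new closed orbits in iii) adapts \cite[Lemma~3.2]{Shibata}. The proof is in Subsection~\ref{subsect: surgery}.

\begin{lemma}\label{lem: surgery}
Let $g$ be smooth and $T$-generic. Let $\gamma_1,\ldots,\gamma_p$ be distinct prime closed geodesics of length at most $T$, with Jacobi systems $(L_i,Q_i,R_i)$. Let $\Delta_i$ be a smooth field of algebraic curvature tensors along $\gamma_i$, with Jacobi operator $B_i$. Then there are smooth metrics $g_\varepsilon$, for small $\varepsilon>0$, with the following properties as $\varepsilon\to0$.
\begin{itemize}
\item[i)] We have $g_\varepsilon\to g$ in $C^1$, and $\limsup\|g_\varepsilon-g\|_{C^2}\leq C\max_i\sup|\Delta_i|_g$. The constant $C$ depends only on $n$ and on the bi-Lipschitz constant between $g$ and the reference metric.
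\item[ii)] If $[a',b']$ contains the sectional curvatures of $g$, and those of $\Rm+\Delta_i$ along $\gamma_i$ for all $i$, then $[a'-o(1),b'+o(1)]$ contains those of $g_\varepsilon$.
\item[iii)] Let $\varepsilon_k\to0$, and let $\zeta_k$ be a closed geodesic of $g_{\varepsilon_k}$ of length at most $T$. Along a subsequence, one of the following holds.
\begin{itemize}
\item[1)] We have $g_{\varepsilon_k}=g$ near $\zeta_k$, and $\zeta_k$ is not an iterate of any $\gamma_i$.
\item[2)] For some $i$ and $q$, we have $\zeta_k=\gamma_i^q$, and its Jacobi system is $(qL_i,Q_i^q,R_i+B_i)$.
\item[3)] For some $i$, $q$ and $s\in[0,1]$, the Jacobi systems of $\zeta_k$ converge to $(qL_i,Q_i^q,R_i+sB_i)$, and this limit is degenerate.
\end{itemize}
\end{itemize}
\end{lemma}

\begin{corollary}\label{cor: doubling}
In Lemma~\ref{lem: surgery}, suppose that $2\ell\leq T$ and that $g$ has no elliptic closed geodesic of length at most $\ell$. Suppose that the $\gamma_i$ are all its prime elliptic closed geodesics of length at most $2\ell$, and that $B_i$ destabilizes $(L_i,Q_i,R_i)$. Then, for small $\varepsilon$, the metric $g_\varepsilon$ has no elliptic closed geodesic of length at most $2\ell$. Moreover, $g_\varepsilon=g$ near every closed geodesic of $g_\varepsilon$ of length at most $\ell$.
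\end{corollary}
\begin{proof}
Suppose that one of the conclusions fails for geodesics $\zeta_k$ of $g_{\varepsilon_k}$, where $\varepsilon_k\to0$, and apply iii). Note that $L_i>\ell$. In case 3), we have $q\geq2$, because $(L_i,Q_i,R_i+sB_i)$ is non-degenerate. Then the lengths tend to $qL_i>2\ell$, which is impossible. In case 2), $\zeta_k$ is non-elliptic and longer than $\ell$. In case 1), the two metrics agree near $\zeta_k$, and $\zeta_k$ is non-elliptic by the choice of the $\gamma_i$. So neither conclusion fails for $\zeta_k$.
\end{proof}

\section{Proof of Theorem~\ref{thm: criterion} a)}\label{sect: a}
The proof has finitely many steps. Each step doubles the length up to which there is no elliptic closed geodesic. It may change the curvature by a definite amount and create many longer closed geodesics. We do not need to locate these, only to know that they are bracketed.

Fix $T$. We say that a smooth metric has the property $\mathcal{P}(\ell)$ if it satisfies (O1) and has no elliptic closed geodesic of length at most $\ell$. The given metric has the property $\mathcal{P}(2^{-j}T)$ for large $j$, since it has no closed geodesic that short. So it suffices to pass from $\mathcal{P}(\ell)$ to $\mathcal{P}(2\ell)$ when $2\ell\leq T$.

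Let $g$ have the property $\mathcal{P}(\ell)$. This property is $C^2$-open, so we may assume that $g$ is $T$-generic. Let $\gamma_1,\ldots,\gamma_p$ be its prime elliptic closed geodesics of length at most $2\ell$. Their systems $(L_i,Q_i,R_i)$ have barriers $R_i^\pm$. By Lemma~\ref{lem: destabilize}~i), they are destabilized by perturbations $B_i$ such that
\begin{equation}\label{eq: between}
 a<R_i^-<R_i+sB_i<R_i^+<b\qquad\text{for all }s\in[0,1].
\end{equation}
We apply Lemma~\ref{lem: surgery} to
\[\Delta_i=\mathcal{E}\left(R_i+B_i,\tfrac{a+b}{2}\right)-\Rm,\]
whose Jacobi operator is $B_i$. The sectional curvatures of $g$ and of $\Rm+\Delta_i$ lie in a compact subinterval of $(a,b)$. Hence $g_\varepsilon$ satisfies $a<K<b$ for small $\varepsilon$. By Corollary~\ref{cor: doubling}, it has no elliptic closed geodesic of length at most $2\ell$.

It remains to show that, for small $\varepsilon$, the closed geodesics of $g_\varepsilon$ of length at most $T$ are bracketed. Otherwise, take counterexamples $\zeta_k$ for a sequence $\varepsilon_k\to0$, and apply Lemma~\ref{lem: surgery}~iii). In case 1), $\zeta_k$ has the same Jacobi system for $g$ and for $g_{\varepsilon_k}$, so it is bracketed. By \eqref{eq: between}, every iterate of $(L_i,Q_i,R_i+sB_i)$ is bracketed. This excludes case 2), and together with Lemma~\ref{lem: open} it excludes case 3). Thus $g_\varepsilon$ has the property $\mathcal{P}(2\ell)$ for small $\varepsilon$. \qed

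\section{Proof of Theorem~\ref{thm: criterion} b)}\label{sect: b}
We continue the doubling indefinitely, now with the small perturbations of Lemma~\ref{lem: destabilize}~ii). Their $C^2$ norms are summable, but we cannot make them as small as we like, so openness alone says nothing about the limit. We use in addition that their $C^1$ norms are arbitrarily small.

We may assume that $\eta\leq1$. Put
\[\beta=b+2,\qquad \ell_j=2^j\cdot\frac{16\sqrt\beta}{\eta},\qquad \eta_j=\sum_{0\leq i<j}\frac{8\sqrt\beta}{\ell_i}<\eta.\]
Let $g_0$ be the metric given by part a) for $T=\ell_0$, and use it as the reference metric. We construct smooth metrics $g_j$, and numbers $\rho_j>1$ and $0<d_j\leq1/2$, with the following properties.
\begin{itemize}
\item[(A$_j$)] The curvature of $g_j$ satisfies $a-\eta_j<K<b+\eta_j$.
\item[(B$_j$)] For $i\leq j$, the Poincar\'e map of every closed geodesic of $g_j$ of length at most $\ell_i$ has spectral radius greater than $\rho_i$.
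\item[(C$_j$)] For $i\leq j$, we have $\|g_j-g_i\|_{C^1}<d_i$. If $j\geq1$, then $\|g_j-g_{j-1}\|_{C^2}\leq C'/\ell_{j-1}$, where $C'$ depends only on $n$ and $\beta$.
\item[(D$_j$)] Let $\tilde g$ be a $C^2$ metric with $\|\tilde g-g_j\|_{C^1}\leq d_j$. For every closed geodesic of $\tilde g$ of length at most $\ell_j$, there is a closed geodesic of $g_j$ whose initial vector and length are within $2^{-j}$ of its own.
\end{itemize}
Once $g_j$ is known to have no elliptic closed geodesic of length at most $\ell_j$, Lemma~\ref{lem: compact} provides $\rho_j$ and $d_j$. This settles the case $j=0$.

Suppose that $g_j$ has been constructed. Choose a smooth $2\ell_j$-generic metric $g$ with $\|g-g_j\|_{C^2}<1/\ell_j$. We take it so close to $g_j$ that (A$_j$), (B$_j$) and the $C^1$ inequalities in (C$_j$) also hold for $g$. Since $d_0\leq1/2$, we have $\frac12g_0\leq g\leq\frac32g_0$.

Let $\gamma_1,\ldots,\gamma_p$ be the prime elliptic closed geodesics of $g$ of length at most $2\ell_j$. Their systems satisfy $L_i>\ell_j\geq2\pi\sqrt\beta$ and $R_i\leq\beta-1$. By Lemma~\ref{lem: destabilize}~ii), they are destabilized by perturbations with $\|B_i\|<7\sqrt\beta/\ell_j$. We apply Lemma~\ref{lem: surgery} with $T=2\ell_j$ and $\Delta_i=\mathcal{E}(B_i,0)$, and put $g_{j+1}=g_\varepsilon$ for a small $\varepsilon$.

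The sectional curvatures of $\Delta_i$ are at most $\|B_i\|$ in absolute value, so (A$_{j+1}$) follows from part ii) of that lemma. Part i) gives (C$_{j+1}$). By Corollary~\ref{cor: doubling}, the closed geodesics of $g_{j+1}$ of length at most $\ell_j$ are closed geodesics of $g$ with the same Poincar\'e maps. This gives (B$_{j+1}$) for $i\leq j$. By the same corollary, $g_{j+1}$ has no elliptic closed geodesic of length at most $\ell_{j+1}$. So we can choose $\rho_{j+1}$ and $d_{j+1}$, and the induction is complete.

By (C$_j$), the sequence $g_j$ converges in $C^2$ to a metric $g_\infty\geq\frac12g_0$, and $\|g_\infty-g_j\|_{C^1}\leq d_j$ for all $j$. By (A$_j$), its curvature lies in $[a-\eta,b+\eta]$. Let $\zeta$ be a closed geodesic of $g_\infty$, and fix $i$ such that $\zeta$ is shorter than $\ell_i$. By (D$_j$), it is the limit of closed geodesics $\zeta_j$ of $g_j$, which are shorter than $\ell_i$ for large $j$. By (B$_j$), their Poincar\'e maps have spectral radius greater than $\rho_i$. By Lemma~\ref{lem: compact}, the Poincar\'e map of $\zeta$ has spectral radius at least $\rho_i>1$. Hence $\zeta$ is not elliptic. \qed

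\section{Proof of Theorem~\ref{thm: main} from Theorem~\ref{thm: criterion}}\label{sect: main}
\subsection{The initial metric and its closed geodesics}
Write $\mathbb{R}^{n+1}=\mathbb{C}^r\oplus\mathbb{R}^e$ with $e\in\{0,1\}$. Since $n\geq3$, we have $r\geq2$. Let $J(z,w)=(\ii z,0)$, and let $X(x)=Jx$ be the corresponding Killing field of the unit sphere. In this section, norms and products of vectors in $\mathbb{R}^{n+1}$ are Euclidean, and covectors are identified with vectors by the round metric.

Fix $c\in(1/4,1/3)$. Let $g_c$ be the metric on $S^n$ whose dual norm is
\begin{equation}\label{eq: h}
 h(x,\xi)=\sqrt{\nu^2+c\mu^2},\qquad\text{where }\nu=|\xi|\text{ and }\mu=\langle\xi,Jx\rangle.
\end{equation}
This is a Cheeger deformation \cite{Cheeger} of the round metric. For odd $n$, it is a Berger metric. Let $v,w\in T_xS^n$ be orthonormal for the round metric. We check in Subsection~\ref{subsect: curvature} that the plane spanned by the velocities with momenta $v$ and $w$ has curvature
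\begin{equation}\label{eq: K}
 K=\frac{1+3c\langle Jv,w\rangle^2/(1+c|X|^2)}{1+c\left(\langle v,X\rangle^2+\langle w,X\rangle^2\right)}.
\end{equation}
In particular,
\begin{equation}\label{eq: K bounds}
 \frac1{1+c}\leq K\leq1+3c<2\quad\text{everywhere},\qquad K\leq\frac{1+4c}{1+c}<\frac74\quad\text{on }S^n\cap\mathbb{C}^r.
\end{equation}

We describe the geodesic flow as is done for the Katok metrics \cite{Ziller}. The Hamiltonian flow $\Psi^t$ of $\nu$ rotates the frame $(x,\xi/|\xi|)$ by the angle $t$ in the plane $\Pi=\operatorname{span}(x,\xi)$. The flow of $\mu$ is $e^{tJ}$. These two flows commute and are $2\pi$-periodic. So on $\{h=1\}$, the geodesic flow is $\Psi^{t\nu}\circ e^{tc\mu J}$. An orbit has period $L$ iff $e^{Lc\mu J}$ preserves $\Pi$ and rotates it by the angle $-L\nu$. There are two kinds of prime closed geodesics.

\emph{Hopf circles.} If $\Pi$ is a complex line in $\mathbb{C}^r$, then $|\mu|=\nu=(1+c)^{-1/2}$, and the geodesic is the circle $\Pi\cap S^n$. Take $v=X$ in \eqref{eq: K}. Then $Jv=-x$ is orthogonal to $w$, and we get
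\begin{equation}\label{eq: hopf}
 L=\frac{2\pi}{\sqrt{1+c}},\qquad R\equiv\frac1{1+c}.
\end{equation}

\emph{The other geodesics.} If $\Pi$ is not a complex line in $\mathbb{C}^r$, then $|\mu|<\nu$. For $\tau\notin\pi\mathbb{Z}$, the only planes invariant under $e^{\tau J}$ are the complex lines in $\mathbb{C}^r$. Hence $Lc\mu=l\pi$ for an integer $l$. If $l$ is even, then $e^{l\pi J}=\Id$, and $L\nu$ is an even multiple of $\pi$. If $l$ is odd, then $e^{l\pi J}=(-\Id)\oplus\Id$, which acts on $\Pi$ as a rotation only if $\Pi\subset\mathbb{C}^r$. In that case $L\nu$ is an odd multiple of $\pi$, and the geodesic lies in $S^n\cap\mathbb{C}^r$. Write $L\nu=j\pi$ and $\lambda=L/\pi$. Since $h=1$, we obtain
\begin{equation}\label{eq: lengths}
 \lambda^2=j^2+l^2/c,\qquad j\equiv l\pmod 2,\qquad j>|l|/c\geq3|l|.
\end{equation}
If $l=0$, then $j=2$, because the geodesic is prime.

\subsection{Construction of the barriers}
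\begin{lemma}\label{lem: barriers}
Let $a_c=\dfrac{(1+3c)^2}{4(1+c)}$. If $0<a<a_c$ and $b>9/4$, then $g_c$ satisfies $a<K<b$, and all its closed geodesics are bracketed in $(a,b)$.
\end{lemma}

This lemma implies Theorem~\ref{thm: main}. Indeed, $a_c\to3/4$ as $c\to1/3$. So for $\delta<1/3$, we can choose $c$, $a$, $b$ and $\eta>0$ with $(a-\eta)/(b+\eta)>\delta$. We apply Theorem~\ref{thm: criterion} and multiply the resulting metrics by $b+\eta$.

\begin{proof}[Proof of Lemma~\ref{lem: barriers}]
Since $c<1/3$, we have $a_c<1/(1+c)$, and the curvature bounds follow from \eqref{eq: K bounds}. It is enough to find barriers for the system $(L,Q,R)$ of a prime closed geodesic. By Lemma~\ref{lem: neutral}, an upper barrier exists as soon as some system $(L,Q,\tilde R)$ with $R<\tilde R<b$ is not strongly stable. The same holds for lower barriers.

\emph{Upper barriers.} Put $\lambda=L/\pi$, and let $k$ be a positive integer. For $\tilde R\equiv k^2/\lambda^2$, the Poincar\'e map is $(-1)^k(Q^{-1}\oplus Q^{-1})$. It has an eigenvector of the form $(v,0)$, on which $\kappa$ vanishes. So it suffices to find $k$ with
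\begin{equation}\label{eq: k}
 \lambda^2R<k^2\leq\tfrac94\lambda^2.
\end{equation}
For a Hopf circle we take $k=2$, by \eqref{eq: hopf}. For the other geodesics we use \eqref{eq: K bounds} and \eqref{eq: lengths}.
\begin{itemize}
\item If $l=0$, then $\lambda=2$ and $R<2$. We take $k=3$.
\item If $l$ is odd, then $j\geq5$ and $R\leq(1+4c)/(1+c)<7/4$. For $j\geq7$, the interval $[\sqrt7\lambda/2,3\lambda/2]$ has length greater than $1$, and we take an integer in it. For $j=5$, we have $|l|=1$ and $\lambda^2=25+1/c>28$. We take $k=7$. The second inequality in \eqref{eq: k} is clear, and the first follows from
\[49-\frac{1+4c}{1+c}\left(25+\frac1c\right)=\frac{(1-3c)(17c-1)}{c(1+c)}>0.\]
\item If $l\neq0$ is even, then $j\geq8$ and $R\leq1+3c<2$. For $j\geq12$, the interval $[\sqrt2\lambda,3\lambda/2]$ has length greater than $1$, and we take an integer in it. For $j=8$ and $j=10$, we have $|l|=2$. We take $k=13$ and $k=15$ respectively, since for $1/4<c<1/3$,
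\begin{align*}
 j=8:&\quad(1+3c)\lambda^2=76+192c+4/c<152<13^2<171<\tfrac94\lambda^2,\\
 j=10:&\quad(1+3c)\lambda^2=112+300c+4/c<224<15^2<252<\tfrac94\lambda^2.
\end{align*}
\end{itemize}

\emph{Lower barriers for Hopf circles.} For a constant $\tilde R>0$, the eigenvalues of the Poincar\'e map are the numbers $\bar\omega\exp(\pm\ii L\tilde R^{1/2})$, where $\omega$ is an eigenvalue of $Q$. Since $r\geq2$, a Hopf circle moves in a non-trivial family of Hopf circles. So it has a non-zero periodic normal Jacobi field, and $1$ is an eigenvalue of $P$. By \eqref{eq: hopf}, we have $LR^{1/2}=2\pi-\varphi$, where $\varphi=2\pi c/(1+c)$. Hence $e^{\pm\ii\varphi}$ are eigenvalues of the real matrix $Q$. Now
\[L\sqrt{a_c}=\frac{\pi(1+3c)}{1+c}=\pi+\varphi.\]
So the system $(L,Q,a_c)$ has the eigenvalue $-1$, and it is not strongly stable. As $a<a_c<R$, a lower barrier exists.

\emph{Lower barriers for the other geodesics.} These are given by the following claim, whose proof ends the section.
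\end{proof}

\begin{claim}\label{claim: twist}
Let $(L,Q,R)$ be the system of a prime closed geodesic of $g_c$ which is not a Hopf circle. Then $(L,Q,R+u)$ is non-elliptic for all small $u<0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim: twist}]
Let $A_u$ be the square of the Poincar\'e map of $(L,Q,R+u)$. Consider the quadratic form $F_u(v)=\Omega(A_uv,v)$ on $\mathbb{R}^{2m}$. Its polarization is $\frac12\Omega((A_u-A_u^{-1})v,w)$, so its determinant is $2^{-2m}\det(A_u-A_u^{-1})$. If the system is elliptic, then the real matrix $A_u-A_u^{-1}$ has purely imaginary spectrum, and this determinant is non-negative. Hence it suffices to show that $F_u$ has signature $(1,2m-1)$ for small $u<0$.

We first compute $F_0$. Regard $h$ as a function of $(\nu,\mu)$, with partial derivatives $h_\nu$ and $h_\mu$. The time $2L$ map of its Hamiltonian flow is $\Phi=\Psi^{2Lh_\nu}\circ e^{2Lh_\mu J}$. On our orbit, both angles are multiples of $2\pi$. So at a point of the orbit,
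\begin{equation}\label{eq: DPhi}
 D\Phi(v)=v+2L\left(\dd h_\nu(v)\,V_\nu+\dd h_\mu(v)\,V_\mu\right).
\end{equation}
Here $V_f$ is the Hamiltonian vector field of $f$, defined by $\Omega(V_f,\cdot)=\dd f$ with $\Omega=\sum_i\dd x_i\wedge\dd\xi_i$. The space of normal Jacobi fields is symplectically identified with $\ker\dd h/\mathbb{R}V_h$, and $A_0$ is the map induced by $D\Phi$. On $\ker\dd h$, we have $\nu\,\dd\nu+c\mu\,\dd\mu=0$. Using $h=1$, we get from \eqref{eq: h} and \eqref{eq: DPhi} that
\[F_0(v)=2L\left(\dd\nu(v)^2+c\,\dd\mu(v)^2\right)=2L\left(c+\frac{c^2\mu^2}{\nu^2}\right)\dd\mu(v)^2.\]
The vectors $V_\nu=(\xi/|\xi|,-|\xi|x)$ and $V_\mu=(Jx,J\xi)$ are independent, since $\Pi$ is not invariant under $J$. So $\dd\mu$ does not vanish identically on $\ker\dd h$. Thus $F_0$ is non-negative and has rank one. Its kernel is the hyperplane $H=\{\dd\mu=\dd\nu=0\}$, and $A_0$ is the identity on $H$ by \eqref{eq: DPhi}.

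Next, let $v\in H\setminus\{0\}$. Let $y_u$ solve $y''+(R+u)y=0$ with initial data $v$, and put $z=\partial_uy_u|_{u=0}$. The function $\langle z,y_0'\rangle-\langle z',y_0\rangle$ vanishes at $t=0$, and its derivative is $|y_0|^2$. Since $A_0v=v$, we get
\[\frac{\dd}{\dd u}\Big|_{u=0}F_u(v)=\Omega\left(\frac{\dd A_u}{\dd u}\Big|_{u=0}v,\,A_0v\right)=\int_0^{2L}|y_0|^2\,\dd t>0.\]
So for small $u<0$, the form $F_u$ is negative definite on $H$, while it stays positive on a fixed vector outside $H$. Its signature is therefore $(1,2m-1)$.
\end{proof}

\appendix
\section{Appendix}
\subsection{Changing the curvature along closed geodesics}\label{subsect: surgery}
\begin{proof}[Proof of Lemma~\ref{lem: surgery}]
The $\gamma_i$ have disjoint tubular neighborhoods. We describe $g_\varepsilon$ in one of them and drop the index $i$. Use Fermi coordinates $(t,x)\in\mathbb{R}\times\mathbb{R}^m$, in which $(t,x)$ is identified with $(t+L,Qx)$. The index $0$ refers to $t$, and $i,j,k,l$ now refer to $x$. In these coordinates, $g$ is Euclidean up to $O(|x|^2)$, and $g_{00}=1-\langle R(t)x,x\rangle+O(|x|^3)$.

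Define a symmetric tensor $G$ by
\[G_{00}=-\Delta_{0i0j}x^ix^j,\qquad G_{0k}=-\tfrac23\Delta_{0ikj}x^ix^j,\qquad G_{kl}=-\tfrac13\Delta_{kilj}x^ix^j,\]
with summation over repeated indices. These formulas are $\mathrm{O}(m)$-equivariant, so $G$ is well defined near $\gamma$. By the Bianchi identity, at $x=0$ we have
\begin{equation}\label{eq: linearized}
 \tfrac12\left(\partial_\beta\partial_\sigma G_{\alpha\tau}+\partial_\alpha\partial_\tau G_{\beta\sigma}-\partial_\alpha\partial_\sigma G_{\beta\tau}-\partial_\beta\partial_\tau G_{\alpha\sigma}\right)=\Delta_{\alpha\beta\sigma\tau}
\end{equation}
for all $\alpha,\beta,\sigma,\tau\in\{0,\ldots,m\}$. Recall that the curvature tensor of a metric is the same expression in its coefficients, plus terms which are quadratic in the Christoffel symbols.

Fix a smooth function $\chi:\mathbb{R}\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put
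\[\chi_\varepsilon(r)=\chi\left(\frac{\log r}{\log\varepsilon}\right),\qquad g_\varepsilon=g+\chi_\varepsilon(|x|)\,G.\]
Then $\chi_\varepsilon=1$ for $r\leq\varepsilon^2$ and $\chi_\varepsilon=0$ for $r\geq\varepsilon$. Moreover,
\begin{equation}\label{eq: cutoff}
 r|\chi_\varepsilon'(r)|+r^2|\chi_\varepsilon''(r)|=O(1/|\log\varepsilon|).
\end{equation}
Since $G$ is quadratic in $x$, the tensor $\chi_\varepsilon G$ tends to $0$ in $C^1$. Its second derivatives equal $\chi_\varepsilon(|x|)\,\partial^2G(t,0)+o(1)$, uniformly. This proves i). By \eqref{eq: linearized}, the curvature tensor of $g_\varepsilon$ at $(t,x)$ is
\begin{equation}\label{eq: new curvature}
 \Rm(t,0)+\chi_\varepsilon(|x|)\Delta(t)+o(1)\qquad\text{as }(\varepsilon,x)\to0.
\end{equation}
Up to the error term, this is a convex combination of $\Rm$ and $\Rm+\Delta$, which proves ii). Along $\gamma$, the metrics $g_\varepsilon$ and $g$ have the same $1$-jet. So $\gamma$ is a geodesic of $g_\varepsilon$, and its Jacobi system is $(L,Q,R+B)$.

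We turn to iii). By Lemma~\ref{lem: compact}, we may assume that $\zeta_k$ converges in $C^1$ to a closed geodesic $\zeta$ of $g$ of length at most $T$. If $\zeta$ is not an iterate of one of the chosen geodesics, then it is disjoint from all of them, because $g$ is $T$-generic. In this situation 1) holds for large $k$. So let $\zeta=\gamma^q$. For large $k$, the curve $\zeta_k$ is then the graph of a function $x_k(t)$ with
\[x_k(t+qL)=Q^qx_k(t),\qquad r_k=\max_t\left(|x_k|+|x_k'|\right)\to0.\]
If $r_k=0$ for infinitely many $k$, then 2) holds. Assume from now on that $r_k>0$.

A graph $x(t)$ is a geodesic iff $(x^j)''=-\Gamma^j(v,v)+(x^j)'\,\Gamma^0(v,v)$, where $v=(1,x')$. All Christoffel symbols of $g_\varepsilon$ are $O(|x|)$, and $\Gamma^j_{00}=-\frac12\partial_j(g_\varepsilon)_{00}+O(|x|^2)$, uniformly in $\varepsilon$. By \eqref{eq: cutoff}, the functions $y_k=x_k/r_k$ therefore satisfy
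\begin{equation}\label{eq: rescaled}
 y_k''+\left(R+\chi_{\varepsilon_k}(r_k|y_k|)B\right)y_k=o(1)|y_k|.
\end{equation}
In particular, $|y_k''|\leq C|y_k|$. By Gronwall's inequality, $|y_k|+|y_k'|$ is bounded below by a positive constant. Passing to a subsequence, we may assume that $y_k\to y$ in $C^1$ and that $\chi_{\varepsilon_k}(r_k)\to s\in[0,1]$. The pair $(y,y')$ never vanishes, so $y$ has a finite set $Z$ of zeros in $[0,qL]$. By \eqref{eq: cutoff},
\[\left|\chi_{\varepsilon_k}(r_k|y_k|)-\chi_{\varepsilon_k}(r_k)\right|\leq C\,\frac{\bigl|\log|y_k|\bigr|}{|\log\varepsilon_k|}.\]
Hence $\chi_{\varepsilon_k}(|x_k|)\to s$ uniformly on compact subsets of $[0,qL]\setminus Z$. We pass to the limit in the integrated form of \eqref{eq: rescaled} by dominated convergence, and find $y''+(R+sB)y=0$. As $y\neq0$ and $y(t+qL)=Q^qy(t)$, the system $(qL,Q^q,R+sB)$ is degenerate.

Finally, the arclength parameters and the parallel frames along $\zeta_k$ converge uniformly to those along $\gamma^q$, since $g_{\varepsilon_k}\to g$ in $C^1$. By \eqref{eq: new curvature}, the Jacobi operators of $\zeta_k$ are uniformly bounded, and they converge to $R+sB$ uniformly on compact subsets of $(0,qL)\setminus Z$. This is 3).
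\end{proof}

\subsection{Curvature of the initial metric}\label{subsect: curvature}
We verify \eqref{eq: K}. Give $S^n\times\mathbb{R}$ the product of the round metric and $\dd\tau^2/c$, and consider the map $(x,\tau)\mapsto e^{\tau J}x$. At $\tau=0$, it pulls a covector $\xi$ back to $(\xi,\langle\xi,X\rangle)$, whose norm is $h(x,\xi)$. Its fibers are the orbits of the Killing field $V=(X,-1)$, and $|V|^2=|X|^2+1/c$. So the map is a Riemannian submersion onto $(S^n,g_c)$. The velocity with momentum $v$ has the horizontal lift $\hat v=(v,c\langle v,X\rangle)$.

Let $v,w$ be orthonormal for the round metric. Then
\[|\hat v\wedge\hat w|^2=1+c\left(\langle v,X\rangle^2+\langle w,X\rangle^2\right),\]
and the curvature tensor of the product takes the value $1$ on $(\hat v,\hat w,\hat v,\hat w)$. For horizontal extensions of $\hat v$ and $\hat w$, the vertical part of $[\hat v,\hat w]$ has norm
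\[\frac{|\dd V^\flat(\hat v,\hat w)|}{|V|}=\frac{2|\langle Jv,w\rangle|}{|V|}.\]
O'Neill's formula now gives $K\,|\hat v\wedge\hat w|^2=1+3\langle Jv,w\rangle^2/|V|^2$, which is \eqref{eq: K}.

\end{document}
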